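# Branched resolutions of Spin(7)- and G₂-orbifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Majewski resolves a compact Spin(7)-orbifold along a codimension-four stratum, given a harmonic resolution parameter that avoids all walls and satisfies an "isentropicity" condition. We remove the isentropicity condition for every isotropy group. For isotropy $\{\pm1\}$ we also allow the parameter to vanish and branch along a surface, where we glue in Yang Li's Calabi–Yau metric on $\mathbb C^3$. Dimensional reduction gives the branched Joyce–Karigiannis construction of $G_2$-manifolds proposed by Li and Yan.

## 1. Results

### 1.1 Setting

Let $(X,\Phi)$ be a compact connected orbifold with a torsion-free Spin(7)-structure. Assume that its singular set $S$ is a smooth 4-manifold, and that along each component $X$ is modelled on $\mathbb R^4\times\mathbb H/\Gamma$ with $\Gamma\subset\mathrm{Sp}(1)$ finite.

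The normal cone bundle $N_0\to S$ has a radius function $r$, a Levi-Civita connection $H_0$, and the Cayley form
$$\Phi_0=\mathrm{vol}_S+\underline\omega^0+\mathrm{vol}^0,\qquad \underline\omega^0=\sum_i\sigma_i\wedge\omega^0_i .$$
Here $(\sigma_i)$ is a local frame of $\Lambda^2_+T^*S$, and $(\omega_i^0)$, $\mathrm{vol}^0$ are the flat hyperkähler triple and the volume form of the fibres.

An *ALE bundle* over an open set $U\subset S$ is a smooth bundle $N\to U$ of Kronheimer's hyperkähler ALE manifolds. Its triple $(\omega_i)$ transforms like $(\omega_i^0)$, and its end is identified with that of $N_0$ so that $\omega_i-\omega_i^0=O(r^{-4})$. This bound is locally uniform on $U$ and persists under base derivatives and fibre derivatives $r\nabla$. The *period* of $N$ is
$$\zeta=\sum_i\sigma_i\otimes[\omega_i]\in\Omega^2_+(U,\mathcal H),$$
where $\mathcal H$ is the flat bundle of second cohomology groups of the fibres. Since $\zeta$ is self-dual, it is harmonic if it is closed.

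Every section $\zeta$ that avoids the root walls is the period of an ALE bundle ([K], [M, §5.3]). For $\Gamma=\{\pm1\}$, avoiding the walls means being nowhere zero.

### 1.2 Previous results

- Joyce [J] resolved flat orbifolds, and certain non-flat ones with isolated singularities.
- Joyce and Karigiannis [JK] resolved $G_2$-orbifolds with isotropy $\{\pm1\}$, given a nowhere zero, possibly twisted, harmonic 1-form on the singular set. They list forms with zeros as an open problem [JK, §8].
- Majewski's main theorem [M, §6.2] resolves $(X,\Phi)$ for general $\Gamma$, provided that $\zeta$ is harmonic, **avoids the walls**, and the resolution is **isentropic**. Whether isentropicity holds in general is left open in [M, §7.2.1].

Li [L1, §1] and Yan [Y, §5.2] proposed allowing the harmonic form in [JK] to branch, with Li's metric on $\mathbb C^3$ as the local model. To my knowledge this has not been carried out.

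### 1.3 New results

**Definition.** A *resolution datum* assigns to each component of $S$ one of the following.

**(R)** An ALE bundle with closed period.

**(B)** If $\Gamma=\{\pm1\}$: a closed surface $\Sigma$ and, on its complement, a nowhere zero closed self-dual form $\zeta$ with values in a flat Euclidean line bundle. Near each point of $\Sigma$ we require
$$\zeta=\pm\, b\,\mathrm{Re}\big(\sqrt{y/2}\;dw\wedge dy\big)+o(|y|^{1/2}).\tag{1.1}$$
Here $b>0$ is a smooth function on $\Sigma$, and $y$ is a complex normal Fermi coordinate. The symbols $(dw,dy)$ denote a matching smooth oriented orthonormal complex coframe of $T\Sigma\oplus N\Sigma$, extended by parallel transport along normal geodesics.

We write $\Sigma$ for the union of the branch surfaces and $N\to S\setminus\Sigma$ for the ALE bundle. In case (B), $N$ is written down in §3.1.

**Theorem A.** *For every resolution datum and all small $t>0$ there is a compact smooth 8-manifold $X_t$ with a torsion-free Spin(7)-structure $\Phi_t$. The manifold is obtained from $X$ by replacing the normal cones by the fibres of $N$, and a neighbourhood of $\Sigma$ by a $\mathbb C^3$-bundle over $\Sigma$. As $t\to0$:*

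1. *$X_t\to X$ in the Gromov–Hausdorff sense, and $\Phi_t\to\Phi$ smoothly on compact subsets of $X\setminus S$.*
2. *At length scale $t$ over $s\in S\setminus\Sigma$, the smooth limit is $\mathbb R^4\times N_s$. At length scale $t^{4/3}$ over a point of $\Sigma$, it is the product of $\mathbb R^2$ with a rescaling of Li's metric on $\mathbb C^3$.*
3. *If $\Sigma=\emptyset$, then $\Phi_t$ differs from the closed form (3.4) by $O(t^{2-\epsilon})$ in $C^0$, for every $\epsilon>0$.*

The case $\Sigma=\emptyset$ is Majewski's existence statement without the isentropicity hypothesis. The case $\Sigma\neq\emptyset$ allows the period to meet the wall. The proof does not use the analysis of [M]. We also answer the question left open there.

**Proposition B.** *Every resolution of type (R) is isentropic.*

Now let $Y$ be a compact connected torsion-free $G_2$-orbifold whose singular set is a smooth 3-manifold $L$. A *nondegenerate $\mathbb Z_2$-harmonic 1-form* on $L$ is a two-valued closed and coclosed 1-form, branched along a link, which near the link equals $\pm b\,\mathrm{Re}(\sqrt{y/2}\,dy)+o(|y|^{1/2})$ with $b>0$ smooth (see [D2]). The link may be empty.

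**Theorem C.** *Suppose that $Y$ has isotropy $\{\pm1\}$ and that $L$ carries a nondegenerate $\mathbb Z_2$-harmonic 1-form with no zeros off its branch link. Then $Y$ is the Gromov–Hausdorff limit of compact smooth torsion-free $G_2$-manifolds $Y_t$, with smooth convergence off $L$. Their holonomy is $G_2$ if and only if the underlying space of $Y$ has finite fundamental group.*

Yan's preprint [Y, Theorem 1.3 and §5.2] shows the following. If a compact oriented Riemannian 3-manifold has a harmonic 1-form whose zeros are all transverse, then, for the same metric, it has a nondegenerate $\mathbb Z_2$-harmonic 1-form with no zeros off the branch link. Together with Theorem C this gives:

**Corollary D.** *The conclusion of Theorem C holds if $Y$ has isotropy $\{\pm1\}$ and $L$ carries an ordinary harmonic 1-form whose zeros are all transverse.*

**Method.** The smallest scale in the construction is $\tau=t^{4/3}$. Joyce's perturbation theorem needs an error whose $L^2$ norm is much smaller than $\tau^4$, and ours is about $\tau^3$. We close the gap by working in a Morrey space. The key point is that the energy of harmonic 4-forms on small balls in $\mathbb R^2\times\mathbb C^3$ decays with an exponent strictly greater than 2 (Proposition 5.3).

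**Conventions.** We write $D=d+d^*$. The number $\epsilon>0$ is arbitrarily small, and constants may depend on it. We fix a smooth cutoff $\chi_0$ equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. A tensor is $O'(m)$ if its $k$-th derivatives are $O(mr^{-k})$ for all $k\ge0$.

## 2. A perturbation theorem

Let $\Theta$ be Joyce's equivariant retraction from a neighbourhood of the Cayley forms onto them [J, §10.5]. If $\Omega$ is Cayley and $\eta$ is small and anti-self-dual (ASD), then
$$\Theta(\Omega+\eta)=\Omega+\eta-Q(\eta),$$
where $Q$ is smooth and vanishes to second order. For $\Psi$ in the domain of $\Theta$ we use the metric of $\Theta(\Psi)$, and we call $e(\Psi)=\Psi-\Theta(\Psi)$ the *defect*.

A complete oriented Riemannian 8-manifold $Z$ has property $\mathrm{Dec}(\nu,C)$ if every closed ASD 4-form $h$ on any ball $B(z,R)$ satisfies
$$\int_{B(z,R')}|h|^2\le C\,(R'/R)^\nu\int_{B(z,R)}|h|^2\qquad(0<R'\le R).$$
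This property is scale invariant. A ball $B(x,R)$ in a complete manifold is *$\delta$-modelled on $Z$* if $B(x,2R)$ has an oriented embedding in $Z$ under which the two metrics differ by at most $\delta$ in $C^0$.

**Lemma 2.1.** *Let $F$ be complete, and let $h$ be closed and coclosed on $B_R\times B^F_R\subset\mathbb R^k_w\times F$. For $j=0,1$,*
$$\sup_{|w|\le R/2}\|\partial_w^jh(w,\cdot)\|^2_{L^2(B^F_{R/2})}\le CR^{-k-2j}\|h\|^2_{L^2},$$
*with $C$ depending only on the dimensions. In particular, every $\mathbb R^4\times F^4$ has $\mathrm{Dec}(4,C)$ with a universal $C$.*

*Proof.* Compactly supported forms satisfy $\|D\alpha\|^2=\|\partial_w\alpha\|^2+\|D_F\alpha\|^2$. Every $w$-derivative of $h$ is killed by $D$. Applying the identity to Lipschitz cutoffs of these derivatives gives
$$\|\partial_w^jh\|_{L^2(B_{3R/4}\times B^F_{3R/4})}\le C_jR^{-j}\|h\|_{L^2}\quad\text{for all }j.$$
Now apply the Sobolev embedding on $B_{3R/4}\subset\mathbb R^k$ to functions with values in $L^2(B^F_{R/2})$. For the last assertion, integrate over $|w|\le R'$. ∎

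The next lemma is a Campanato iteration (compare [G]).

**Lemma 2.2.** *Given $0<\mu<\nu$ and $C_0$, there are $\delta,C>0$ with the following property. Suppose that $B(x,R)$ is $\delta$-modelled on a space with $\mathrm{Dec}(\nu,C_0)$. Let $\eta$ be ASD with $d\eta=d\psi$ on this ball, and assume $\int_{B(x,R')}|\psi|^2\le AR'^\mu$ for all $R'\le R$. Then*
$$\int_{B(x,R')}|\eta|^2\le CR'^\mu\Big(A+R^{-\mu}\int_{B(x,R)}|\eta|^2\Big)\qquad(R'\le R).$$

*Proof.* Use the balls about $x$ and the Hodge star of the model space. On $B=B_{R_1}$, with $R_1\le R/2$, the form $\xi=\eta-\psi$ is closed and $|\xi^+|\le C(\delta|\eta|+|\psi|)$.

Let $v$ be the orthogonal projection of $2\xi^+$ onto the $L^2$-closure of $d\Omega^3_c(B)$. For $v'$ in this closure, $\int v\wedge v'=0$, so
$$\langle v^+,v'\rangle=\tfrac12\langle v,v'\rangle=\langle\xi^+,v'\rangle .$$
Thus $(\xi-v)^+$ is coclosed, hence closed. Therefore $h=(\xi-v)^-$ is closed and ASD, and $\|\xi-h\|\le3\|\xi^+\|$.

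Put $I(R_1)=\int_{B_{R_1}}|\eta|^2$. The decay of $h$ gives, for $0<\vartheta<1$,
$$I(\vartheta R_1)\le C'(\vartheta^\nu+\delta^2)I(R_1)+C'AR_1^\mu .$$
Choose $\vartheta$ and then $\delta$ so that $C'(\vartheta^\nu+\delta^2)\le\vartheta^\mu/2$, and iterate. ∎

Define
$$\|\psi\|_*=\|\psi\|_{C^{1,1/2}}+\sup_{x,R}R^{-\mu/2}\|\psi\|_{L^2(B(x,R))}.$$

**Theorem 2.3.** *Let $\mu,\nu,C_0,\delta$ be as in Lemma 2.2, and let $c,C_1>0$. Let $\Psi$ be a smooth closed 4-form in the domain of $\Theta$, on a compact connected 8-manifold. Assume:*

1. *every point is the centre of a coordinate unit ball in which the metric is $C_1$-equivalent to the Euclidean one and $\|\Theta(\Psi)\|_{C^3}\le C_1$;*
2. *every ball of radius $c\cdot\mathrm{diam}$ is $\delta$-modelled on a space with $\mathrm{Dec}(\nu,C_0)$.*

*If $\|e(\Psi)\|_*\le\epsilon_0$, then there is a smooth torsion-free Spin(7)-structure $\Phi'$ with $\|\Phi'-\Psi\|_*\le C\|e(\Psi)\|_*$. It is invariant under all symmetries of $\Psi$. The constants $\epsilon_0>0$ and $C$ depend only on $\mu,\nu,C_0,c,C_1$.*

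*Proof.* Given a 4-form $\psi$, let $\psi'$ be its coexact part and put $P\psi=\psi'-*\psi'$. Then $P\psi$ is ASD, $dP\psi=d\psi$, and $\|P\psi\|_{L^2}\le\sqrt2\|\psi\|_{L^2}$.

Lemma 2.2 with $R=c\cdot\mathrm{diam}$ bounds the second term of $\|P\psi\|_*$ by $C\|\psi\|_*$. The operator $d$ has injective symbol on ASD forms, so interior Schauder estimates then bound the first term. Hence $\|P\psi\|_*\le C\|\psi\|_*$.

For small $\eta,\eta'$ we also have
$$\|Q(\eta)-Q(\eta')\|_*\le C(\|\eta\|_*+\|\eta'\|_*)\|\eta-\eta'\|_* .$$
So $\eta\mapsto P(e(\Psi)+Q(\eta))$ is a contraction on a small ball. Its fixed point is invariant under the symmetries of $\Psi$ and satisfies $\|\eta\|_*\le C\|e(\Psi)\|_*$ and
$$d\eta=de(\Psi)+dQ(\eta).\tag{2.1}$$
The Cayley form $\Phi'=\Theta(\Psi)+\eta-Q(\eta)$ has $d\Phi'=d\Psi=0$, so it is torsion-free. Equation (2.1) is quasilinear with injective symbol when $|\eta|$ is small, so $\eta$ is smooth. ∎

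## 3. The approximate solution away from Σ

### 3.1 Eguchi–Hanson bundles

Write $\mathbb H/\{\pm1\}=\{z\in\mathbb C^3:z\cdot z=0\}$, with
$$z=u(e_1+ie_2)/\sqrt2,\qquad u=r^2/2,\qquad (e_1,e_2,e_3)\in SO(3).$$
Put $(\theta_1,\theta_2,\theta_3)=(e_1\cdot de_2,\ e_2\cdot de_3,\ e_3\cdot de_1)$. The flat triple is $\frac12d(u\theta_i)$. For $\zeta\in\mathbb R^3\setminus0$, the Eguchi–Hanson space $\mathrm{EH}_\zeta$ is the completion of $\{u>|\zeta|\}$ with the triple
$$\omega_i=\tfrac12\,d\Big(u\theta_i+u^{-1}\sum_j(2\zeta_i\zeta_j-|\zeta|^2\delta_{ij})\theta_j\Big).\tag{3.1}$$
Its periods are $\pm4\pi\zeta_i$. It depends only on $\pm\zeta$, equivariantly under rotations and dilations. So a nowhere zero two-valued form $\zeta=\sum\zeta_i\sigma_i$ defines an ALE bundle whose period is a constant multiple of $\zeta$. This is the bundle $N$ in case (B).

### 3.2 A closed form on N

We adapt Donaldson's adiabatic formalism [D1]. Compare also [JK] and [M, §5.3].

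Extend $r$ positively, and $H_0$ arbitrarily, over the compact part of $N$. A connection $H$ gives forms a type (base degree, fibre degree), and $d=d_f+d_H+d^{2,-1}$. Let $F^i$ denote the forms of base degree at least $i$. This filtration does not depend on $H$.

Let $\mathcal A^p$ denote the forms that are $O(r^p)$, with all derivatives, in the metric $g_S+r^{-2}g_{\rm fibre}$, locally uniformly on the base. It is preserved by $d$. We use two standard facts.

**(F1)** *Let $p\ne0$. A $d_f$-closed form in $\mathcal A^p$ of positive fibre degree has a $d_f$-primitive in $\mathcal A^p$ if its fibrewise class vanishes. The class is taken in $H_c^*$ for $p<0$ and in $H^*$ for $p>0$.*

To see this, integrate radially, from infinity if $p<0$ and outwards if $p>0$. This reduces the problem to a compact manifold with boundary. In a local trivialisation the primitive is given by a fixed continuous linear operator, and these operators are patched by a partition of unity on the base. Our fibres have $H^1=H^1_c=H^3=H^4=0$ and $H^2_c\cong H^2$ over $\mathbb R$.

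**(F2)** *For a function $v\in\mathcal A^{-4}$, the fibrewise equation $\Delta f=v$ has a unique decaying solution, and $f\in\mathcal A^{-2+\epsilon}$.*

This holds because $\Delta$ is an isomorphism between the weighted Hölder spaces of rates $-2+\epsilon$ and $-4+\epsilon$ [J, §8.3], and depends smoothly on the base point.

Put $\underline\omega=\sum\sigma_i\wedge\omega_i$, and let $\mathrm{vol}$ be the fibre volume form.

**Lemma 3.1.** *There is a unique connection $H=H_0+A$ with $|A|=O(r^{-2})$ such that $d_H\underline\omega=0$ and $d_H\mathrm{vol}=0$. It satisfies $A=O(r^{-3+\epsilon})$, also after applying base derivatives and $r\nabla$.*

*Proof.* Regard $A$ as a 1-form on the base with values in vertical vector fields. Then
$$d_H\underline\omega=d_{H_0}\underline\omega+d_f(TA),\qquad d_H\mathrm{vol}=d_{H_0}\mathrm{vol}+(\mathrm{div}A)\wedge\mathrm{vol},$$
where $T$ is contraction with $\underline\omega$, up to sign. Under the metric identifications, $T=\pm\sum J_i\otimes I_i$, where $J_i$ and $I_i$ are the quaternionic structures of the base and the fibre. Hence $T^2=3\pm2T$ and $T^{-1}=(T\mp2)/3$. The fields $I_i\nabla f$ are Hamiltonian, so they are divergence free. For $f$ of type $(3,0)$ we obtain
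$$\mathrm{div}(T^{-1}d_ff)=\mp\tfrac23\sum_j\nabla_j\nabla_jf.\tag{3.2}$$

On the cone, $d_{H_0}\underline\omega^0=0$ and $d_{H_0}\mathrm{vol}^0=0$. Therefore $d_{H_0}\underline\omega\in\mathcal A^{-2}$. This form is $d_f$-closed, and its fibrewise class is $d\zeta=0$. By (F1) it equals $d_f\xi$ with $\xi\in\mathcal A^{-2}$.

Then $A=T^{-1}(d_ff-\xi)$ solves the first equation for every $f$. By (3.2), the second becomes $\Delta f=v$ with $v\in\mathcal A^{-4}$, and (F2) solves it.

The difference of two solutions is $T^{-1}d_ff$, with $f$ fibrewise harmonic and $\nabla f=O(r^{-2})$. Such an $f$ is bounded, hence constant on each fibre. ∎

From now on we regard $\underline\omega$ and $\mathrm{vol}$ as forms on $N$ by means of $H$. On the end,
$$\underline\omega-\underline\omega^0\in F^2\mathcal A^{-2+\epsilon},\qquad \mathrm{vol}-\mathrm{vol}^0\in\mathcal A^\epsilon.\tag{3.3}$$

Let $E=r\partial_r$, $\alpha_1=\frac12\iota_E\underline\omega^0$ and $\alpha_2=\frac14\iota_E\mathrm{vol}^0$. Cartan's formula gives
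$$d\alpha_1=\underline\omega^0+\psi_1,\qquad d\alpha_2=\mathrm{vol}^0+\psi_2 .$$
Here $\psi_1$ and $\psi_2$ are curvature terms of types $(4,0)$ and $(2,2)$, whose coefficients are quadratic in linear fibre coordinates. Let $\chi$ be a cutoff supported on the end and equal to 1 near infinity.

**Lemma 3.2.** *There are closed forms $\Psi_1,\Psi_2$ on $N$ with*
$$\Psi_1-\underline\omega-\chi\psi_1\in F^4\mathcal A^{-2+\epsilon},\qquad \Psi_2-\mathrm{vol}-\chi\psi_2\in F^2\mathcal A^{\epsilon}.$$
*Where $\chi=1$ we have $\Psi_j=d\alpha_j+d\kappa_j$, with $\kappa_1\in F^2\mathcal A^{-2+\epsilon}$ and $\kappa_2\in\mathcal A^\epsilon$.*

*Proof.* By Lemma 3.1 and (3.3), $d(\underline\omega+\chi\psi_1)$ is a closed form of type $(4,1)$ in $\mathcal A^{-2+\epsilon}$. By (F1) it has a primitive of type $(4,0)$ in $\mathcal A^{-2+\epsilon}$. Subtracting this primitive from $\underline\omega+\chi\psi_1$ gives $\Psi_1$. Integrating $\Psi_1-d\alpha_1$ along $E$ from infinity gives $\kappa_1$.

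Next, $\xi=\mathrm{vol}+\chi\psi_2-d(\chi\alpha_2)$ lies in $\mathcal A^\epsilon$, and $d\xi\in F^2$ by Lemma 3.1. By (F1), choose $\kappa'\in\mathcal A^\epsilon$ with $\xi-d\kappa'\in F^1$. The $(1,3)$-part of $\xi-d\kappa'$ is then $d_f$-closed, so we can choose $\kappa''\in\mathcal A^\epsilon$ with $\xi-d\kappa'-d\kappa''\in F^2$. Put $\kappa_2=\kappa'+\kappa''$ and $\Psi_2=d(\chi\alpha_2+\kappa_2)$. ∎

In case (B), choose the operators in (F1) once, on a single Eguchi–Hanson space. Average them over its compact isometry group and transport them to every fibre by scaling. The construction is then local on the base, commutes with isometries and scalings, and depends continuously on the data in $C^\infty$. We call this *naturality*.

### 3.3 Gluing N to X

Identify a neighbourhood of $S$ with part of $N_0$ by the exponential map. Since $S$ is totally geodesic, the Jacobi equation shows that a radially parallel coframe differs from the model coframe by $O(r^2)$. Since $\Phi$ is parallel, $\Phi-\Phi_0=O'(r^2)$. The radial Poincaré lemma gives
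$$\Phi=\mathrm{vol}_S+d\alpha_1+d\alpha_2+d\beta,\qquad\beta=O'(r^3).$$

Scale the fibres of $N$ by $t$ and insert them in place of the cones over $S\setminus\Sigma$. Call the resulting manifold $X_t^\circ$. From now on $r$ is the radius measured in $X$, and
$$\Phi_H=\mathrm{vol}_S+t^2\underline\omega+t^4\mathrm{vol},$$
which is exactly a Cayley form.

Let $a$ be a small smooth positive function on $S\setminus\Sigma$, equal near $\Sigma$ to the distance from $\Sigma$. Let $\ell=t|\zeta|^{1/2}$ in case (B), and let $\ell$ be a large constant times $t$ in case (R). Take $\chi=\chi_0(r/\ell)$. In both cases $r\gtrsim\ell$ and
$$\ell/a\asymp(\tau/a)^{3/4},\qquad\tau=t^{4/3}.$$
Define
$$\Psi_t^{\rm out}=\mathrm{vol}_S+t^2\Psi_1+t^4\Psi_2+d(\chi\beta)-d\big(\chi_0(r/a)(t^2\kappa_1+t^4\kappa_2)\big).\tag{3.4}$$
This form is closed, and equals $\Phi$ where $r\ge3a$ and $\chi=1$. We extend it by $\Phi$. It is then defined on $\{a+r\ge C\tau\}\subset X_t^\circ$, where $a+r$ is read as 1 far from $S$.

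**Proposition 3.3.** *Put $m=(\ell/a)^{4-\epsilon}(a/r)^2$.*

*(a) On $\{r\le4a,\ a\ge C\tau\}$ we have, uniformly in $t$,*
$$\Psi_t^{\rm out}=\Phi_H+\chi\,(\Phi-\Phi_0)+O'(m),\qquad e(\Psi_t^{\rm out})=O'(m).\tag{3.5}$$

*(b) For every $\delta>0$ there is $c>0$ such that, at each point with $a+r\ge\tau/c$, the ball of radius $c(a+r)$ is $\delta$-modelled on $\mathbb R^8$ or on the product of $\mathbb R^4$ with an ALE space.*

*Proof.* (a) First work over a compact subset of $S\setminus\Sigma$. There $a\asymp1$ and $m\asymp t^{4-\epsilon}r^{-2}$. A form in $\mathcal A^p$ of fibre degree at most $j$ is now $O'((r/t)^pr^{-j})$.

So the remainders in Lemma 3.2, multiplied by $t^2$ and $t^4$ respectively, are $O'(m)$. The term $d\chi\wedge\beta$ is $O'(t^2)$ and is supported where $r\asymp t$. The last term of (3.4) is $O'(t^{4-\epsilon})$ and is supported where $r\asymp1$. This proves the first formula.

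Where $r\le3\ell$, we have $\chi(\Phi-\Phi_0)=O'(m)$, which bounds the defect. Where $r\ge3\ell$, write $\Phi=G^*\Phi_0$ with a bundle automorphism $G=1+O'(r^2)$. By (3.3), $\Phi_H-\Phi_0=O'((t/r)^{4-\epsilon})$. Hence the Cayley form $G^*\Phi_H$ equals $\Phi_H+\Phi-\Phi_0+O'(m)$, which again bounds the defect.

Near $\Sigma$, rescale $X$ by $1/a(s)$ about a point $s$, and normalise $\zeta$ so that $|\zeta(s)|=1$. By (1.1) and interior elliptic estimates, the resulting data on the ball of radius $1/2$ in $S$ range over a $C^\infty$-precompact family, with $\zeta$ bounded away from zero. The parameter $t$ becomes $\ell/a$. By naturality the estimates above hold uniformly, and they become (3.5).

(b) Suppose first that $r/a$ is small. Trivialise $N$ over a small ball in $S$, linearly on the end. The fibre metrics vary by $O(\text{base distance}/a)$, and the horizontal spaces tilt by $O(r/a)$. By (3.5) the metric is close to the product metric.

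If instead $r/a$ is bounded below and $\tau/(a+r)$ is small, then the metric is close to that of $X$. Balls of radius much smaller than $r$ are then nearly Euclidean. ∎

## 4. Li's metric

Let $M=\mathbb C^3$, with coordinate $x$. Put $y=x\cdot x$ and $\hat\rho=\big(|y|^2+\sqrt{|x|^2+1}\big)^{1/2}$. We use the following theorem of Li [L1], in the form given in [L2, estimate (15)]. See also [Sz] and [CR].

**Theorem 4.1 (Li).** *There is a complete Kähler metric $\omega=i\partial\bar\partial\varphi$ on $M$ with $\omega^3=\frac32\prod_j i\,dx_j\wedge d\bar x_j$ and*
$$\varphi=\tfrac12|y|^2+\sqrt{|x|^2+\hat\rho}+\varphi' .$$
*Outside a compact set, $|\nabla^k\varphi'|\le C_{k,\epsilon}\,\hat\rho^{-1+\epsilon}|x|^{-k/2}$ for all $k\ge0$ and $\epsilon>0$. The function $\hat\rho$ is comparable to $1+\mathrm{dist}(0,\cdot)$.*

Since $\varphi'\to0$, the maximum principle shows that $\varphi$ is unique. It is therefore invariant under $SO(3)$, multiplication by $e^{i\vartheta}$, and conjugation. On $\mathbb C_w\times M$ we get the torsion-free Cayley form
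$$\Phi_M=\tfrac12\big(\tfrac i2dw\wedge d\bar w+\omega\big)^2+\sqrt2\,\mathrm{Re}(dw\wedge dx_1\wedge dx_2\wedge dx_3).$$
It is invariant under translations in $w$ and under the compact group $K$ generated by
$$SO(3),\qquad (w,x)\mapsto(e^{-3i\vartheta}w,e^{i\vartheta}x),\qquad (w,x)\mapsto(\bar w,\bar x).$$
Below, *invariant* refers to both groups.

We now identify this space with an instance of §3. The map
$$x=z+\frac{y\bar z}{2|z|^2}\qquad(z\cdot z=0,\ \ 2|z|^2>|y|)\tag{4.1}$$
parametrises the complement of the vanishing spheres $\{|x|^2=|y|\}$. Put
$$\varphi_f=\sqrt{|x|^2+|y|}=u+|y|/2u,\qquad dx_1\wedge dx_2\wedge dx_3=dy\wedge\Omega_y .$$
For $y>0$ we have $x=(f_+e_1+if_-e_2)/\sqrt2$ with $f_\pm=u\pm y/2u$. On the fibre, use $\mathrm{Im}\,\partial\varphi_f=\mathrm{Im}(\bar x\cdot dx)/2\varphi_f$ and $\Omega_y=\iota_x(dx_1\wedge dx_2\wedge dx_3)/2y$ to compute
$$i\partial\bar\partial\varphi_f=\tfrac12d(f_-\theta_1),\qquad \sqrt2\,\Omega_y=\tfrac12d(f_+\theta_2+if_-\theta_3).$$
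By circle equivariance, the fibre over any $y\neq0$ is thus (3.1) with $\zeta_1=0$ and $\zeta_2+i\zeta_3=\sqrt{y/2}$.

Take $\sigma_1=\frac i2(dw\wedge d\bar w+dy\wedge d\bar y)$ and $\sigma_2-i\sigma_3=dw\wedge dy$. Then $\mathbb C\times(M\setminus0)$ is the space $X_1^\circ$ built from the flat orbifold $\mathbb C^2\times\mathbb H/\{\pm1\}$ and the datum
$$\zeta^0=\pm\mathrm{Re}\big(\sqrt{y/2}\;dw\wedge dy\big).$$
Let $\Psi^0$ be the corresponding form (3.4), with $t=1$ and $a=|y|$. It is invariant by naturality.

Choose a function $\rho$ of $(|y|,r)$ that is homogeneous of degree one, smooth and positive away from the origin, and equal to $|y|$ for $r\le4|y|$. Regard it as a function on $M$, and modify it invariantly on a compact set so that it is smooth and $\rho\ge1$. At infinity,
$$\rho\asymp\hat\rho,\qquad r\asymp|x|^{1/2},\qquad \rho^{1/4}\lesssim r\lesssim\rho .$$

**Lemma 4.2.** *For large $\rho$, $\ \Phi_M-\Psi^0=O'(\rho^{-1+\epsilon}r^{-2})$.*

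*Proof.* Suppose $r\ge3|y|$. Then $\Psi^0$ is the flat form. By (4.1), $x-z=O'(|z|\rho^{-3})$, so the holomorphic volume forms and complex structures agree up to $O'(\rho^{-3})$. Also $\varphi=\frac12|y|^2+u+O'(\rho^{-1+\epsilon})$. The claim follows in this region.

Suppose $r\le4|y|$. Then $\hat\rho-|y|=O'(r^2/\rho)$, so
$$\omega=\tfrac i2dy\wedge d\bar y+\omega_f+O'(\rho^{-1+\epsilon}r^{-2}),\qquad\omega_f=i\partial\bar\partial\varphi_f .$$
Let $H$ be the sum of the $w$-plane and the $\omega_f$-orthogonal complement of the fibres in $M$. Then $\omega_f=\omega_1+\omega_f^{2,0}$, and $dy\wedge\Omega_y$ has type $(1,2)$ because $H$ is complex. Both forms are closed, so $d_H\omega_1=0$ and $d_H(dy\wedge\Omega_y)=0$. Hence $d_H\underline\omega=0$ and $d_H\mathrm{vol}=0$.

Over $|y|\asymp1$, (4.1) gives $\omega_f-\omega_1^0\in\mathcal A^{-2}$. Thus $H-H_0=O(r^{-3})$ and $\omega_f^{2,0}\in\mathcal A^{-2}$. By uniqueness, $H$ is the connection of Lemma 3.1.

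Homogeneity in $x$ now gives $\omega_f^{2,0}=O'(|y|^{-1}r^{-2})$. So $\Phi_M=\Phi_H+O'(\rho^{-1+\epsilon}r^{-2})$. By (3.5), with $\Phi=\Phi_0$, the same is true of $\Psi^0$. ∎

In particular $|d\rho|\le C$, and $M$ has bounded geometry at scale $\rho^{1/4}$.

## 5. Energy decay on ℝ² × M

**Lemma 5.1.** *Let $R$ be large, let $2R\le R'\le4R$, and let $1\le k\le4$. Every closed $L^2$ $k$-form $\xi$ on $\{R<\rho<R'\}\subset M$ equals $d\beta$ with $\|\beta\|_{L^2}\le CR\|\xi\|_{L^2}$.*

*Proof.* **Reduction to the link.** Choose a vector field $V$ with $V\rho=\rho$ by interpolating, with a cutoff in $r/|y|$, between two fields. On $r\le|y|$ it is half the Euler field of $\mathbb C^3$. On $r\ge2|y|$ it is the dilation field of the cone $\mathbb C\times\mathbb H/\{\pm1\}$.

By Lemma 4.2 the flow of $V$ for bounded time is uniformly bi-Lipschitz, and $|V|\asymp\rho$. So the annulus, rescaled by $1/R$, is uniformly bi-Lipschitz to the product of an interval with the rescaled level set $L_R=\{\rho=R\}$.

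The circle action identifies $\{r\le|y|\}\subset L_R$ with the mapping torus of $x\mapsto-x$ on a truncated Eguchi–Hanson space, whose core has size $\asymp R^{-3/4}$. After a uniformly bi-Lipschitz change, the metric of $L_R$ has two properties:

- it is locally a product on this mapping torus;
- as $R\to\infty$ it converges, smoothly away from the singular circle, to an orbifold metric on $S^5/\mathbb Z_2$.

The averaged homotopy operator along the interval is bounded on $L^2$. By Hodge theory it therefore suffices to prove
$$\|\alpha\|\le C\|D\alpha\|\quad\text{for $k$-forms on $L_R$, uniformly for large }R.\tag{5.1}$$

**An estimate on Eguchi–Hanson space.** The $L^2$ harmonic forms there are spanned by one 2-form $\varpi=O(r^{-4})$, dual to the sphere [H]. The rate $-1$ lies between the consecutive indicial roots $-3$ and $0$ of $D$. So $D$ is Fredholm from $\{r^{-1}\alpha,\nabla\alpha\in L^2\}$ to $L^2$, with kernel $\mathbb R\varpi$ [LM]. The $L^2$-projection $\Pi$ onto $\mathbb R\varpi$ is continuous on this domain, because $r\varpi\in L^2$. This gives the scale-invariant inequality
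$$\|r^{-1}(\alpha-\Pi\alpha)\|\le C\|D\alpha\|.\tag{5.2}$$

**Proof of (5.1).** Suppose that $R_n\to\infty$, $\|\alpha_n\|=1$ and $\|D\alpha_n\|\to0$. Let $\alpha_n'=\phi\alpha_n$, where $\phi$ is a fixed radial cutoff supported in the mapping torus and equal to 1 near its core. Apply $\Pi$ fibrewise on the untruncated mapping torus, where it commutes with $D$.

The normalised forms $\varpi$ tend to zero in $L^2(\mathrm{supp}\,d\phi)$. Hence $D\Pi\alpha'_n=\Pi D\alpha_n'\to0$. The map $x\mapsto-x$ reverses the orientation of the sphere, so it sends $\varpi$ to $-\varpi$. The coefficients of $\Pi\alpha_n'$ are therefore antiperiodic functions on the circle whose derivatives tend to zero in $L^2$. Thus $\Pi\alpha_n'\to0$.

By (5.2) and the product identity used in Lemma 2.1, $r^{-1}(\alpha'_n-\Pi\alpha'_n)$ is bounded in $L^2$. So no $L^2$ mass concentrates on the singular circle. By Rellich's theorem, a subsequence converges to a form $\alpha$ on $S^5/\mathbb Z_2$ with $\|\alpha\|=1$ and $D\alpha=0$ off the circle.

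The circle has codimension four, so there are cutoffs around it whose gradients tend to zero in $L^2$. Hence $D\alpha=0$ everywhere. This is impossible, since $H^k(S^5/\mathbb Z_2;\mathbb R)=0$. ∎

**Lemma 5.2.** *There is $\gamma\in(0,\frac12)$ such that every compactly supported form $\alpha$ of degree 2, 3 or 4 on $M$ satisfies*
$$\|\rho^{-\gamma}\alpha\|_{L^2}\le C\|\rho^{1-\gamma}D\alpha\|_{L^2}.$$

*Proof.* We first show that, for $p\in\{0,1\}$, a closed form $\xi$ of degree 2, 3 or 4 has a primitive with
$$\|\rho^{p-1}\beta\|\le C\|\rho^p\xi\|.\tag{5.3}$$
Cover $M$ by $U_0=\{\rho<4R_0\}$ and $U_j=\{2^jR_0<\rho<2^{j+2}R_0\}$ for $j\ge1$, with $R_0$ large. The set $U_0$ is contractible, because the flow of $V$ retracts $\mathbb C^3$ into it. Together with Lemma 5.1 this gives primitives $\beta_j$ on $U_j$ with $\|\beta_j\|\le C2^j\|\xi\|_{L^2(U_j)}$.

On $U_j\cap U_{j+1}$, Lemma 5.1 gives $\beta_{j+1}-\beta_j=dv_j$ with $\|v_j\|\le C2^j\|\beta_{j+1}-\beta_j\|$. On this overlap set $\beta=\beta_j+d(\phi_jv_j)$, where $\phi_j$ goes from 0 to 1 across it and $|d\phi_j|\le C2^{-j}$. These forms fit together, and summing over $j$ gives (5.3).

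Now let $\alpha$ have degree 2 or 3. By (5.3) we can write $d\alpha=d\beta$ with $\|\beta\|\le C\|\rho\,d\alpha\|$. We can then write $\alpha-\beta=d\beta'$ with $\|\rho^{-1}\beta'\|\le C\|\alpha-\beta\|$. From
$$\|\alpha\|^2=\langle\alpha,\beta\rangle+\langle d^*\alpha,\beta'\rangle$$
we obtain $\|\alpha\|\le C\|\rho D\alpha\|$. Degree 4 follows by the Hodge star.

Finally apply this inequality to $\rho^{-\gamma}\alpha$. The extra term is at most $C\gamma\|\rho^{-\gamma}\alpha\|$, which is absorbed when $\gamma$ is small. ∎

**Proposition 5.3.** *The space $\mathbb R^2\times M$ has $\mathrm{Dec}(\nu,C)$ with $\nu=2+2\gamma>2$.*

*Proof.* First consider balls centred on $\mathbb R^2\times\{0\}$, with $1\le R'\le R/4$. We may use products of balls instead, centred at the origin. Let $h$ be closed and ASD. Its coefficients with respect to a constant basis of $\Lambda^*\mathbb R^2$ are forms $\alpha$ on $M$ of degree 2, 3 or 4. They satisfy $|D_M\alpha|\le C|\partial_wh|$.

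Fix $w$ with $|w|\le R/2$. Apply Lemma 5.2 to $\alpha(w,\cdot)$ times a cutoff supported in $B_{R/2}^M$, and then apply Lemma 2.1:
$$\|\alpha(w,\cdot)\|_{L^2(B^M_{R'})}\le CR'^\gamma R^{1-\gamma}\big\|\,|\partial_wh|+R^{-1}|h|\,\big\|_{L^2(\{w\}\times B^M_{R/2})}\le CR'^\gamma R^{-1-\gamma}\|h\|_{L^2}.$$
Squaring and integrating over $|w|\le R'$ gives decay with exponent $\nu$.

For a general centre $z$ there are three ranges of radii.

- For radii above $\rho(z)$, use the case just proved.
- For radii below $c\rho(z)$, with $\rho(z)$ large, the ball is $\delta$-modelled on a space $\mathbb R^4\times F$, by Proposition 3.3(b) and Lemma 4.2. Since $\nu<4$, Lemmas 2.1 and 2.2 (with $\psi=0$) give decay with exponent $\nu$.
- For bounded radii, use bounded geometry and interior estimates.

These ranges cover all radii except for intervals of bounded ratio, which only affect $C$. ∎

## 6. Proof of Theorem A

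Assume first that $\Sigma\ne\emptyset$. Fix $\mu\in(2,\nu)$, put $\epsilon=(\mu-2)/30$, and take $\delta$ from Lemma 2.2. We shall choose a large number $\Lambda$, and then $t$ small depending on $\Lambda$. Constants $C$ are independent of both. The symbol $o(1)$ refers to $t\to0$ with $\Lambda$ fixed.

### Step 1. Interpolation in the model

The form $\xi=\Psi^0-\Phi_M$ is closed and invariant. Its coefficients are closed forms of degree 2, 3 and 4 on $\{\Lambda<\rho<4\Lambda\}\subset M$. By Lemma 4.2 they have $L^2$ norm at most $C\Lambda^{2\epsilon}$, and they are $O'(\Lambda^{-3/2+\epsilon})$.

Take their primitives of least norm. This gives an invariant form $\beta$ with coclosed coefficients and $d\beta=\xi$. By Lemma 5.1, $\|\beta\|_{L^2}\le C\Lambda^{1+2\epsilon}$. Interior estimates on six-dimensional balls of radius $\asymp\Lambda^{1/4}$ give $|\nabla^k\beta|\le C_k\Lambda^{1/4+2\epsilon}$ on $\{2\Lambda\le\rho\le3\Lambda\}$. Put
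$$\Psi^\Lambda=\Phi_M+d\big(\chi_0(\rho/\Lambda)\beta\big).$$
This extends to a closed invariant form on $\mathbb C\times M$, equal to $\Phi_M$ for $\rho\le2\Lambda$ and to $\Psi^0$ for $\rho\ge3\Lambda$. On the annulus $\{2\Lambda\le\rho\le3\Lambda\}\subset M$,
$$\|\Psi^\Lambda-\Phi_M\|_{C^k}\le C_k\Lambda^{-1/2},\qquad\|\Psi^\Lambda-\Phi_M\|_{L^2}\le C\Lambda^{2\epsilon}.\tag{6.1}$$

### Step 2. The manifold

The linear automorphisms of the flat Spin(7)-orbifold $\mathbb C^2\times\mathbb H/\{\pm1\}$ form the group $SO(4)\times SO(3)$. The stabiliser of $\pm\zeta^0$ in $SO(4)$ is generated by $(w,y)\mapsto(e^{-3i\vartheta}w,e^{2i\vartheta}y)$ and conjugation. So the full stabiliser is $K$. The frames along $\Sigma$ in which $\Phi$ is standard and (1.1) holds therefore form a principal $K$-bundle $\mathcal P$. Put
$$W=\mathcal P\times_KM,\qquad\lambda=\tau b^{2/3}.$$

Map the cone coordinates $(y,z)$ of $W_s$ into $X$ as follows. Dilate lengths by $\lambda(s)$. Then use Fermi coordinates, first for $\Sigma\subset S$ and then for $S\subset X$. We have $\lambda^2\sqrt{y/2}=t^2b\sqrt{\lambda y/2}$. So this map identifies the quadrics in $W$ with the Eguchi–Hanson spaces of $t^2\zeta^{\rm lead}$, where $\zeta^{\rm lead}$ is the leading term of (1.1).

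To pass from $\zeta^{\rm lead}$ to $\zeta$, let $q$ be the dilation and minimal rotation of the cone that carries $\pm\zeta^{\rm lead}$ to $\pm\zeta$. By (1.1) and elliptic estimates, $a^k\nabla^k(q-1)\to0$ as $a\to0$, for every $k$. Compose the previous map with the fibrewise map $q^{1-\chi}$.

For fixed small $c$ and large $\rho_0$, this gives an embedding $j_t$ of $\{\rho_0<\rho<c/\tau\}\subset W$ into $X_t^\circ$. Define $X_t$ by removing the part of $X_t^\circ$ enclosed by the image and attaching $\{\rho<c/\tau\}\subset W$ along $j_t$.

About $s\in\Sigma$, trivialise $\mathcal P$ and use a matching normal coordinate $w$ on $\Sigma$, measured in units of $\lambda(s)$. The following hold uniformly in $s$.

**(i)** $\lambda(s)^{-4}j_t^*\Psi_t^{\rm out}\to\Psi^0$ smoothly on compact subsets of $\mathbb C\times\{\rho>\rho_0\}$.

**(ii)** On $\{|w|\le c/\tau,\ \Lambda\le\rho\le c/\tau\}$, the metrics of these two forms are as close as we wish in $C^0$, provided $c$ is small and $\Lambda$ is large.

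For (i), the rescaled orbifold and period converge smoothly to the flat orbifold and $\zeta^0$, and $j_t$ converges to the identity. So (i) follows from naturality.

For (ii), consider first $r\ge3a$. There the metric is that of $X$, written in a chart that is isometric at $s$. Where $r\le4a$, (3.5) shows that both metrics are close to the orthogonal sum of their base and fibre metrics. The map $j_t$ distorts these by factors tending to 1 as $c\to0$. It tilts the horizontal spaces by $O(c)+O(\ell/a)$, and $\ell/a\le C\Lambda^{-3/4}$.

### Step 3. A global closed form

The radial Poincaré lemma on $\mathbb C^3$ gives $\Psi^\Lambda=d\beta^\Lambda$ with $\beta^\Lambda$ invariant. Choose a connection on $\mathcal P$. Define a 3-form $\beta_t$ on $W$ from $\beta^\Lambda$ by substituting $\lambda^{-1}$ times the unit coframe of $\Sigma$ for $dw$, and multiplying by $\lambda^4$.

In the coordinates of Step 2, the connection coefficients and the relative variation of $\lambda$ tend to zero. Hence $\lambda(s)^{-4}d\beta_t\to\Psi^\Lambda$ smoothly on compact sets.

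Consider the bundle over $\Sigma$ with fibre $\{3\Lambda\le\rho\le7\Lambda\}$. On it the form $\xi_t=j_t^*\Psi_t^{\rm out}-d\beta_t$ is closed. By (i), $\tau^{-4}\xi_t=o(1)$ in every $C^k$ norm of the rescaled metric.

The fibre is a fixed compact manifold with boundary, and it has $H^2=H^3=H^4=0$ by Lemma 5.1. Choose a continuous $K$-equivariant right inverse of $d$ on its closed forms of these degrees. Use it to remove in turn the $(0,4)$, $(1,3)$ and $(2,2)$ parts of $\xi_t$ by exact forms. At each stage the leading part is $d_f$-closed, and the process ends because $\dim\Sigma=2$. We obtain $\xi_t=d\kappa_t$ with $\tau^{-4}\kappa_t=o(1)$ in every $C^k$.

Define
$$\Psi_t=d\beta_t+d\big(\chi_0(\rho/2\Lambda)\kappa_t\big)\quad\text{on }\{\rho\le7\Lambda\}\subset W,$$
and $\Psi_t=\Psi_t^{\rm out}$ elsewhere. This is a smooth closed form on $X_t$, and
$$\lambda(s)^{-4}\Psi_t\to\Psi^\Lambda\quad\text{smoothly on compact sets, uniformly in }s.\tag{6.2}$$

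### Step 4. The hypotheses of Theorem 2.3

We apply Theorem 2.3 to $\tau^{-4}\Psi_t$. From now on lengths are in units of $\tau$, so the diameter is $\asymp1/\tau$.

Hypothesis 1 holds with $C_1$ independent of $\Lambda$ and $t$. This follows from (3.5), (6.1), (6.2) and the bounded geometry of $M$.

For hypothesis 2, consider balls of radius $c/\tau$, with $c$ small. Those near the zero section of $W$ are $\delta$-modelled on a rescaling of $\mathbb R^2\times M$, by (ii), Lemma 4.2, (6.1) and (6.2). After decreasing $c$, all the others are $\delta$-modelled on spaces $\mathbb R^4\times F$, by Proposition 3.3(b). All these models have $\mathrm{Dec}(\nu,C_0)$, by Lemma 2.1 and Proposition 5.3.

It remains to estimate the defect $e$. Its $C^2$ norm is at most $C\Lambda^{-1/2}+o(1)$. This also controls the Morrey term for $R\le1$. For $R\ge1$ there are three contributions to $\int_{B_R}|e|^2$. We use that the projections to $S$ and to $\Sigma$ are uniformly Lipschitz on their tubular neighbourhoods.

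*The error in (6.2).* It is $o(1)$ and is supported in $\{\rho\le7\Lambda\}$. It contributes $o(1)R^2$.

*The interpolation region.* By (6.1) it contributes at most
$$C\min\big(\Lambda^{-1}R^8,\ \Lambda^{4\epsilon}R^2\big)\le C\Lambda^{-\epsilon}R^\mu .$$
Here we took the geometric mean with weights $5\epsilon$ and $1-5\epsilon$, and used $\mu=2+30\epsilon$.

*The outer defect.* By (3.5) it is at most $Ca^{-1+\epsilon}r^{-2}$, and it is supported where $a\gtrsim\Lambda$ and $1\lesssim r\le3a$. The integral of its square over a fibre is at most
$$Ca^{-2+2\epsilon}\log a\le C\Lambda^{-\epsilon}a^{\mu-4}.$$
Since $\Sigma$ has codimension two in $S$ and $2<\mu<4$, the integral of $a^{\mu-4}$ over any ball of radius $CR$ in $S$ is $O(R^\mu)$. The contribution is at most $C\Lambda^{-\epsilon}R^\mu$.

Altogether,
$$\|e\|_*\le C\Lambda^{-\epsilon/2}+o(1).$$

### Step 5. Conclusion

Let $\Lambda=\Lambda(t)\to\infty$ so slowly that $\Lambda\tau\to0$ and the $o(1)$ terms above still tend to zero. Theorem 2.3 gives torsion-free structures $\Phi_t$ with $\|\Phi_t-\Psi_t\|_{C^0}\to0$.

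By (3.5) and (6.2), the forms $\Psi_t$ have the limits stated in parts 1 and 2 of Theorem A. So $\Phi_t$ has the same Gromov–Hausdorff and $C^0$ limits. Wherever a rescaling of $\Psi_t$ converges smoothly, interior $L^p$ and Schauder estimates for (2.1) upgrade the convergence of $\Phi_t$ from $C^0$ to $C^\infty$.

Finally suppose $\Sigma=\emptyset$. Put $X_t=X_t^\circ$, and apply Theorem 2.3 to $t^{-4}\Psi^{\rm out}_t$ with $\nu=4$ and $\mu=4-\epsilon$, where $\epsilon$ is again arbitrary. Its hypotheses hold by Proposition 3.3 and Lemma 2.1. In units of $t$, the defect is $O'(t^{2-\epsilon}r^{-2})$ and the diameter is $O(1/t)$. So, for $R\le C/t$,
$$\int_{B_R}|e|^2\le Ct^{4-2\epsilon}\log(1/t)\,R^4\le Ct^{4-4\epsilon}R^\mu .$$
Hence $\|e\|_*\le Ct^{2-2\epsilon}$. This proves existence and part 3, and parts 1 and 2 follow as before. ∎

## 7. The remaining statements

**Proof of Proposition B.** By [M, §4.5], isentropicity is equivalent to degeneration at $E_2$ of the real Leray–Serre spectral sequence of $N\to S$. Only rows 0 and 2 are nonzero. So the only possible differential is
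$$d_3:H^p(S,\mathcal H)\to H^{p+3}(S,\mathbb R).$$
Compare with the spectral sequence for fibrewise compact supports. Its only nonzero rows are 2 and 4, so its $d_3$ vanishes on row 2. Since $H^2_c\cong H^2$ for the fibres, its row 2 maps isomorphically onto row 2 of the first sequence. By naturality of the differentials, $d_3=0$. ∎

**Proof of Theorem C.** Let $\alpha$ be the given 1-form. Put $X=S^1\times Y$ and $\zeta=d\vartheta\wedge\alpha+*_L\alpha$. This form is closed and self-dual. It satisfies (1.1) with $dw=d\vartheta\pm i\,ds$, where $s$ is arclength along the link.

All choices in the construction can be pulled back from $Y$. Then $X_t=S^1\times Y_t$, and $\Psi_t$ is circle invariant. By Theorem 2.3, so is $\Phi_t$.

A Killing field on a compact Ricci-flat manifold is parallel. So $|\partial_\vartheta|^{-1}\iota_{\partial_\vartheta}\Phi_t$ is parallel and descends to a torsion-free $G_2$-structure on $Y_t$. The convergence statements follow from Theorem A.

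The resolved neighbourhood of $L$ has fundamental group $\pi_1(L)$, because the Eguchi–Hanson fibres are simply connected and the meridians of the link become trivial in $\mathbb C^3$. Van Kampen's theorem gives $\pi_1(Y_t)=\pi_1(Y)$. Finally, a compact torsion-free $G_2$-manifold has holonomy $G_2$ exactly when its fundamental group is finite [J, §10.2]. ∎

**Examples of branched data.** Suppose that a stratum with isotropy $\{\pm1\}$ is a Riemannian product $T^2\times C$, where $T^2$ is flat and $C$ has genus $g\ge2$. Let $\mathsf q$ be a holomorphic quadratic differential on $C$ with simple zeros. Then $\zeta=\mathrm{Re}(dw\wedge\sqrt{\mathsf q})$ is a datum of type (B), branched along $4g-4$ tori.

Such a stratum, with $g=10$, occurs in the orbifold $(T^4\times K3)/\mathbb Z_2^3$ of [M, §7.3.2]. Its other strata are Kähler, and their Kähler forms are data of type (R). In the same way, $\mathrm{Re}\sqrt{\mathsf q}$ satisfies the hypothesis of Theorem C on a product stratum $S^1\times C$.
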